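\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ehat}{\widehat{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\pihat}{\widehat{\pi}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Ran}{\mathrm{Ran}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\Nat}{\mathrm{Nat}}
\newcommand{\fib}{\mathrm{fib}}
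\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\tfib}{tfib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Automorphisms of the $p$-complete little disks operads}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be any prime. We show that the $i$th homotopy group of the space of automorphisms of the $p$-complete little $n$-disks operad is the $p$-completed $i$th stable stem for $3\leq i\leq n-2p-5$. In this range, the action of $\Top(n)$ on the operad is the $J$-homomorphism. We also show that, for $n\geq6$, these homotopy groups are finitely generated over $\Z_p$ in every degree $i\geq3$. The proof combines orthogonal calculus with the Lie filtration of configuration spaces to filter the problem by loop order. Each loop order is then bounded using the cohomology of the additive group in characteristic $p$.
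\end{abstract}

\maketitle

\section{Introduction}
Factorization homology knows a manifold only through the ways in which disks fit inside it. The symmetries of the local theory are therefore the automorphisms of the operad $\E_n$ of little $n$-disks, whether or not they come from homeomorphisms. We show that, one prime at a time and in a range of degrees growing with $n$, this operad has exactly the symmetries of a sphere.

We begin with a hint of this answer that comes from Lie algebras. We then state the results and explain why the prime is essential.

\subsection{Structure groups}
In \cite{Kn}, Knudsen constructs enveloping $\E_n$-algebras for spectral Lie algebras, allowing any structure group mapping to $\Top(n)$, and proves a Poincar\'e--Birkhoff--Witt theorem for them. For free algebras, this theorem builds the suspension spectrum of a configuration space out of Thom spectra of diagonals and the spectral Lie operad. The structure group enters only through its action on a sphere, that is, through the $J$-homomorphism. This is the reason for the stable homotopy invariance of configuration spaces proved there.

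That argument forgets both the unstable homotopy types of the configuration spaces and their operadic composition. It is natural to ask how much more of $\Top(n)$ is seen when these are remembered. The universal structure group is the space $\Aut(\E_n)$ of derived automorphisms, and it sits in a sequence
\[O(n)\longrightarrow\Top(n)\longrightarrow\Aut(\E_n)\longrightarrow G(n).\]
Here $G(n)$ is the space of self-equivalences of $S^{n-1}\simeq\E_n(2)$.

\subsection{Automorphisms}
For $n=2$, the automorphisms of the rationalized and completed operads are governed by Grothendieck--Teichm\"uller groups, by theorems of Fresse \cite{Fr} and Horel \cite{Ho}. For $n\geq3$, Fresse, Turchin and Willwacher \cite{Wi,FTW,FW} express the homotopy groups of the automorphisms of the rationalized operad in terms of Kontsevich's graph homology. Using this work, Krannich and Kupers \cite{KK} show that $\Top(n)\to\Aut(\E_n)$ is not an equivalence for $n\geq3$, and they relate the difference to the failure of embedding calculus in codimension zero.

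Much less is known at a prime. Write $\Ehat_n$ for the aritywise $p$-completion of $\E_n$. Boavida de Brito and Horel \cite{BH} construct an action of the pro-$p$ Grothendieck--Teichm\"uller group on $\Ehat_n$, and G\"oppl and Weiss \cite{GW} describe the layers of the filtration of operadic mapping spaces by arity. We know of no calculation in the literature of a homotopy group of $\Aut(\Ehat_n)$ for $n\geq3$, nor of any finiteness statement.

\begin{bigtheorem}\label{thm:A}
Let $p$ be a prime. For $3\leq i\leq n-2p-5$, the action on the space of binary operations induces an isomorphism
\[\pi_i\Aut(\Ehat_n)\xrightarrow{\ \cong\ }\pi_iG(n)\otimes\Z_p\cong\pi_i^s\otimes\Z_p.\]
\end{bigtheorem}

In this range, then, $\pi_i\Top(n)\to\pi_i\Aut(\Ehat_n)$ is the $J$-homomorphism. An $\R^n$-bundle over $S^{i+1}$ gives a trivial bundle of $p$-complete little disks operads exactly when its spherical fibration is trivial at $p$. Moreover, every $p$-complete spherical fibration of rank $n$ over $S^{i+1}$ comes from a bundle of operads. Thus the phenomenon observed in \cite{Kn} persists unstably, in all arities at once, and with all of the operadic structure.

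Our second result has no upper bound on the degree.

\begin{bigtheorem}\label{thm:B}
Let $p$ be a prime and $n\geq6$. Then $\pi_i\Aut(\Ehat_n)$ is a finitely generated $\Z_p$-module for every $i\geq3$.
\end{bigtheorem}

We do not treat the degrees $i\leq2$, and we make no claim that the constants are optimal.

\subsection{Loop order}
The filtration by arity does not converge in any evident way, because its layers do not become more highly connected. Rationally, one regroups the layers by the loop order of a graph and cancels almost everything, by arguments that average over symmetric groups. Even then, polygons survive in every fourth degree below $n$. The rational analogue of Theorem \ref{thm:A} is therefore false, and its proof must use the prime.

We define loop order over the sphere spectrum as the degree in orthogonal calculus with respect to the dimension $n$. We never calculate the differentials of the resulting graph complexes. Instead we use the following observation. If $K$ is a connected graph with $g$ loops and $d>g$, then the derived symmetric power $\Sym^d$ of the reduced chains of $K$ vanishes, being a shift of $\bigwedge^dH_1(K)$. The same expression makes sense when $K$ is empty, and it then computes the weight $d$ cohomology of the additive group. In characteristic $p$, this is nonzero whenever $p$ divides $d$. Dually, there is an operation on functors of a space $M$ that kills the chains on $\Map(K,M)$ and does not kill constant functors.

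\subsection{Sketch of argument}
For an open set $M\subseteq\R^N$ and an inner product space $W$, we define a space $F_k^M(W)$ of formal self-embeddings of $M\times W$. These are defined on configurations of at most $k$ points and move points a bounded distance. When $M$ is a point, this space contains the loops on the $k$-truncated automorphisms of the operad as a retract.

The Lie filtration shows that the part of $F_k^M$ of loop order $g$ is built from the functors $\Map(K,M)$, where $K$ has $g$ loops. On the other hand, if $M$ is a simply connected subset of a cube $D$, then the difference between $F^M$ and $F^D$ is an embedding space for the complement $D\setminus M$, and its tower converges. The operation above kills $F^M$. It therefore bounds $F^D$, a constant functor of $M$, in terms of a convergent tower. This handles every positive loop order. In loop order zero, the same comparison for $\R^N\setminus0\subseteq\R^N$ produces $G(N)$.

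\subsection{Linear outline}
\begin{enumerate}
\item[\S\ref{sec:ran}] We define bounded formal embeddings and compare them with automorphisms of the operad.
\item[\S\ref{sec:loop}] We describe the filtration by loop order and prove the main theorems, assuming two propositions.
\item[\S\ref{sec:complements}--\S\ref{sec:charp}] We prove these two propositions.
\end{enumerate}

\subsection{Sources}
Bounded automorphisms as a functor of a vector space come from Weiss and Williams \cite{WW}. The expectation that orthogonal calculus should match loop order is part of the rational picture described by Randal-Williams \cite{RW}. The filtration in \S\ref{sec:lie} is a fiberwise, bounded form of the one underlying \cite{Kn}, although we construct it directly. Section \ref{sec:complements} adapts ideas of Tillmann and Weiss \cite{TW} and the isotopy extension theorem of Knudsen and Kupers \cite{KnK}. Our passage from a tower of spectra to its $p$-adic limit is modeled on \cite{LDMA}.

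\subsection{Conventions}\label{sec:conventions}
\begin{enumerate}
\item Limits, colimits and fibers are homotopical. An object is $m$-\emph{connective} if its homotopy vanishes in degrees below $m$. We write $SM$ for the unreduced suspension of $M$, so that $S\varnothing=S^0$.
\item A map of pointed spaces of sections is treated as an equivalence if it becomes one after looping. None of the invariants we use can tell the difference.
\item For a tower $Y_\bullet$ with finitely generated abelian $\pi_i$, we write $\pihat_i(Y_\bullet)=\lim_k(\pi_i(Y_k)\otimes\Z_p)$. By compactness, this construction preserves exact sequences.
\item Sheaves are hypercomplete, so equivalences are detected on stalks. Functors preserving filtered colimits are applied stalkwise. For a pointed sheaf $\cG$ and a locally closed set $Z$, we write $\cG_Z$ for the restriction to $Z$, extended by the base point.
\item On a metrizable space of dimension $q$, taking sections lowers connectivity by at most $q$. It therefore commutes with homotopy orbits of bounded below sheaves of spectra by finite groups. On a compact such space, it commutes with filtered colimits, and the sections over a closed set are the colimit of those over its neighborhoods. See \cite[7.1--7.3]{HTT}.
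\item Partitions of $\{1,\dots,j\}$ are ordered by coarsening, from $\hat0$ to $\hat1$. A partition $\mu$ has $|\mu|$ blocks and rank $\rho(\mu)=j-|\mu|$, and $\Delta_\mu$ is the corresponding diagonal.
\item We write $Q_s$ for the $s$th stage of the Goodwillie tower of the identity of pointed spaces. Its $s$th layer at $Y$ is $\Omega^\infty(\Lie(s)\otimes(\Sigma^\infty Y)^{\otimes s})_{h\Sigma_s}$. Here $\Lie(s)$, the $s$th term of the spectral Lie operad, is a finite wedge of spheres of dimension $1-s$. If $Y$ is $q$-connected with $q\geq1$, then the fiber of $Y\to Q_sY$ is $(s+1)q$-connected. See \cite{Go,AM}.
\end{enumerate}

\section{The Ran space}\label{sec:ran}

\subsection{Sheaves and layers}
Let $X$ be a Euclidean space. We write $\Ran(X)$ for the set of its finite subsets, including the empty one. We give it the topology with basis the sets $\Ran(O)$, for $O\subseteq X$ open. A \emph{family} is a subspace $\cR\subseteq\Ran(X)$ closed under passage to subsets, and $\cR_{\leq j}$ consists of its members of cardinality at most $j$.

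A presheaf $\cE$ on $X$ determines a sheaf on each family, with stalks $\cE_S=\colim_{O\supseteq S}\cE(O)$. We denote its sections by $\Gamma(\cR;\cE)$.

Suppose that $\cE$ is pointed. For each $T\subseteq\{1,\dots,j\}$, pull $\cE$ back to $X^j$ along $x\mapsto\{x_a:a\in T\}$. The total fiber of the resulting cube is $\Sigma_j$-equivariant and is trivial outside $\Conf_j(X)$. It thus defines a sheaf $\ell_j\cE$ on $X^j/\Sigma_j$, trivial on the fat diagonal. The following is Weiss's description of layers \cite{We99}, in a form that does not need isotopy invariance.

\begin{lemma}\label{lem:layer}
Let $Z_j\subseteq X^j/\Sigma_j$ consist of the tuples whose underlying set lies in $\cR$. There is a natural fiber sequence
\[\Gamma(Z_j;\ell_j\cE)\longrightarrow\Gamma(\cR_{\leq j};\cE)\longrightarrow\Gamma(\cR_{\leq j-1};\cE).\]
\end{lemma}
\begin{proof}
Let $\iota:\cR_{\leq j-1}\to\cR_{\leq j}$ be the inclusion, and put $\cG=\fib(\cE\to\iota_*\iota^*\cE)$. The stalk $\cG_S$ is trivial for $|S|<j$. If $O$ is a union of $j$ disjoint open sets, then every member of $\cR_{\leq j-1}$ contained in $O$ misses one of them. Hence, for $|S|=j$, the stalk of $\iota_*\iota^*\cE$ at $S$ is $\lim_{T\subsetneq S}\cE_T$.

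Writing $\sigma:Z_j\to\cR_{\leq j}$ for the underlying set, we conclude that $\ell_j\cE\simeq\ell_j\cG\simeq\sigma^*\cG$. The stalk of $\sigma_*\sigma^*\cG$ at $S$ is the product of the $\cG_{\sigma(x)}$ over the finite set $S^j/\Sigma_j$, which is $\cG_S$. Thus $\cG\simeq\sigma_*\sigma^*\cG$.
\end{proof}

In particular, $\Gamma(\cR_{\leq j};-)$ lowers connectivity by a bounded amount.

\subsection{Bounded embeddings}
Fix $N\geq0$ and an inner product space $W$, and put $X=\R^N\times W$. Let $B_r\subseteq X$ be the product of $(-r,r)^N$ with the open ball of radius $r$ in $W$, and let $D=(-1,1)^N$. Unless we say otherwise, $r=2$.

A \emph{piecewise translation} of an open set $O\subseteq X$ is an injective map $x\mapsto x+\delta(x)$ with $\delta:O\to X$ locally constant. Allowing $\delta$ to depend continuously on a point of a simplex, we obtain a simplicial set, pointed by $\delta=0$.

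\begin{definition}
For $M\subseteq\R^N$ open, let $\cE_M(O)$ consist of the piecewise translations with $\delta(O)\subseteq B_r$ that fix the points outside $M\times W$ and keep the others inside $M\times W$. We set
\[F_k^M(W)=\Gamma(\Ran_{\leq k}(X);\cE_M).\]
When $N=0$ and $M$ is a point, we write $F_k(W)$.
\end{definition}

For a finite set $T$ and $x\in(M\times W)^T$, put
\[C_T(x)=\{\delta\in B_r^T:\text{the points }x_a+\delta_a\text{ are distinct and lie in }M\times W\}.\]
The stalk of $\cE_M$ at $S$ is this space for $T=S\cap(M\times W)$. In particular, $\ell_j\cE_M$ is trivial outside the configurations in $M\times W$.

The construction is covariant for inclusions in $M$. It is also covariant in $W$. An isometric embedding $W\to W'$ gives an orthogonal projection $X'\to X$. This induces a continuous map of Ran spaces that does not increase cardinality, and we pull $\delta$ back along the projection.

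The same formula applies to a family of embeddings parametrized by $\Delta^q$, if we take sections over $\Delta^q\times\Ran_{\leq k}(X)$ and let $\delta$ vary continuously with the parameter. By homotopy invariance \cite{HPT}, this does not change the space of sections. As $q$ varies, we obtain a functor $F_k^M$ on the $\infty$-category $\cJ$ of finite dimensional inner product spaces and isometric embeddings. The same argument applies to all the spaces of sections below, whose sheaves are obtained by stalkwise operations from open sets such as $C_T$.

\begin{remark}\label{rem:scaling}
If $M$ is invariant under dilations, then the inclusions given by increasing $r$ are equivalences on sections. Indeed, conjugation by a path of dilations is a homotopy from such an inclusion to an isomorphism. The same holds when $M\subseteq D$ and $r\geq2$. In that case the bound in the direction of $\R^N$ is vacuous, and we dilate $W$ alone. The argument applies over any family invariant under these dilations.

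In particular, the shape of $B_r$ is immaterial for $M=\R^N$, so $F_k^{\R^N}(W)\simeq F_k(\R^N\oplus W)$.
\end{remark}

\begin{example}\label{ex:sphere}
Let $M=\R^N\setminus0$. The stalk of $\ell_1\cE_M$ at a point of $M\times W$ is equivalent to $S^{N-1}$ over $(-r,r)^N\setminus0\cong S^{N-1}\times\R$, and it is contractible elsewhere. Hence $F_1^M(W)\simeq\Omega G(N)$.

For $k\geq2$, pull back a section in $F_k(\R^n)$ along $x\mapsto\{0,x\}$ and form $\delta(x)-\delta(0)$. This defines a map
\[\epsilon:F_k(\R^n)\longrightarrow F_1^{\R^n\setminus0}(0)\simeq\Omega G(n),\]
compatible with increasing $n$. On $F_k^M(\R^{n-N})$ we have $\delta(0)=0$. There $\epsilon$ is the restriction to $F_1^M$, followed by the stabilization $\Omega G(N)\to\Omega G(n)$.
\end{example}

\subsection{Comparison with the operad}
Let $n\geq3$. We write $A_k$ for the derived space of self-maps of the truncation of $\E_n$ to arities at most $k$, pointed by the identity.

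\begin{lemma}\label{lem:completion}
For $i\geq3$, we have $\pi_i\Aut(\Ehat_n)\cong\pihat_i(A_\bullet)$.
\end{lemma}
\begin{proof}
The identity component of $\Aut(\Ehat_n)$ is a component of $\Map(\E_n,\Ehat_n)$, which is the limit of the truncated mapping spaces. By \cite{GW}, the $k$th layer of such a tower is a space of sections over a finite CW pair. Its fiber is the total fiber of the cube formed by forgetting inputs in the target. For the target $\E_n$ this fiber is simply connected and of finite type, and for $\Ehat_n$ it is the $p$-completion of the same space. By induction, $\pi_i$ of the $k$th stage is $\pi_i(A_k)\otimes\Z_p$. These groups are compact, so there is no $\lim^1$ term.
\end{proof}

\begin{proposition}\label{prop: retract}
The tower $\Omega A_\bullet$ is a retract of the tower $F_\bullet(\R^n)$. The map $\epsilon$ is the composite of the retraction with the map $\Omega A_k\to\Omega G(n)$ given by the action on binary operations.
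\end{proposition}
\begin{proof}
Let $\mathcal D_k$ be the $\infty$-category of framed disjoint unions of at most $k$ copies of $\R^n$, and let $\mathcal C_k$ be its slice over $\R^n$. By \cite[\S7]{BW18}, $A_k$ is the space of endofunctors of $\mathcal C_k$ over finite sets. A natural endomorphism of the identity preserves components, so it is invertible. Hence $\Omega A_k$ is the space of all such endomorphisms.

The projection $u:\mathcal C_k\to\mathcal D_k$ is a right fibration, and its space of lifts through itself is contractible by the Yoneda lemma. Hence $\Omega A_k\simeq\mathrm{End}(u)$. Moreover, $\mathcal C_k$ is a localization of the poset $\cP_k$ of open subsets of $\R^n$ that are disjoint unions of at most $k$ disks. This is \cite[2.19]{AF}, whose proof is unaffected by a bound on the number of components. We may therefore restrict $u$ to $\cP_k$.

For $O\subseteq\R^n$ open, let $y(O)$ be the sheaf on $\Ran_{\leq k}(\R^n)$ represented by $\Ran_{\leq k}(O)$. Let $\cH_O$ be the sheaf of piecewise translations with image in $O$. Comparing stalks, $\cH_O$ is the $k$th polynomial approximation to framed embeddings into $O$, so it agrees with framed embeddings on $\cP_k$ \cite{We99,BW13}. Again by comparing stalks, $y$ is left Kan extended from $\cP_k$. It is also left Kan extended from the subposet $\cP_k^r$ of sets whose components have diameter less than $r$. Thus
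\[\Omega A_k\simeq\cN:=\Nat_O(y(O),\cH_O).\]

Let $O^{+r}$ be the $r$-neighborhood of $O$, and put $\cN^r=\Nat_O(y(O),\cH_{O^{+r}})$. The operation $O\mapsto O^{+r}$ has a right adjoint $O\mapsto O^{-r}$, and $O$ is the increasing union of the $O^{-r}$ as $r\to0$. Hence $\cN^r\simeq\Nat_O(y(O^{-r}),\cH_O)$ and $\cN\simeq\lim_{r\to0}\cN^r$.

We claim that $\cN\to\cN^r$ factors through $F_k(\R^n)$, formed with the bound $r$, compatibly in $r$ and $k$. Restricting a bounded section to each $O$ gives a map $F_k(\R^n)\to\cN^r$. Conversely, if $\theta\in\cN$ and $O\in\cP_k^r$, then $\theta_O$ preserves components and so moves points by less than $r$. These sections form a cocone on $y|_{\cP_k^r}$, whose colimit is the terminal sheaf, so they define a point of $F_k(\R^n)$. The composite $\cN\to\cN^r$ is the canonical map on $\cP_k^r$, and hence everywhere. Passing to the limit as $r\to0$ and using Remark \ref{rem:scaling}, we obtain the retraction.

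Finally, the action of $\theta\in\cN$ on $\E_n(2)$ is given by its naturality for the inclusions of two disks in $\R^n$. Explicitly, evaluate $\theta_{\R^n}$ on the pairs $\{0,x\}$ with $|x|=1$ to get a map $S^{n-1}\to\Conf_2(\R^n)$. One homotopy from it to the standard map slides $x$ to $0$. Another comes from naturality for two disks separating $0$ and $x$. Together they form the loop in question. If $\theta$ comes from a section with small $r$, then the second homotopy is the linear one, and the loop is the one defining $\epsilon$.
\end{proof}

\section{Loop order}\label{sec:loop}

\subsection{Orthogonal calculus}
We use the following facts about the polynomial approximations $P_g$ of functors on $\cJ$, with values in pointed spaces or spectra \cite{We95,BO}. We write $S^{gW}$ for the one-point compactification of $\R^g\otimes W$.
\begin{enumerate}
\item[(O1)] $P_g$ preserves finite limits and filtered colimits, and it commutes with $\Omega^\infty$ and with the shift $W\mapsto\R^N\oplus W$. We have $P_0F=\colim_mF(\R^m)$. Polynomial functors of degree at most $g$ are closed under limits.
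\item[(O2)] If $F(W)$ is $((g+1)\dim W-b)$-connective for a constant $b$, then $P_gF$ is trivial.
\item[(O3)] For $g\geq1$, the fiber of $P_gF\to P_{g-1}F$ is $\Omega^\infty\DD_gF$, where $\DD_gF(W)=(\Theta_gF\otimes S^{gW})_{hO(g)}$ for a spectrum $\Theta_gF$ with $O(g)$-action. The functor $\Theta_g$ preserves fiber sequences.
\item[(O4)] For any spectrum $E$, the functor $E\otimes S^{gW}$ is homogeneous of degree $g$.
\end{enumerate}

\subsection{The Lie filtration}\label{sec:lie}
For a $\Sigma_j$-invariant locally closed set $Z\subseteq M^j$, put
\[L_j^M(Z)(W)=\Gamma\big(X^j/\Sigma_j;\,(\ell_j\cE_M)_{(Z\times W^j)/\Sigma_j}\big).\]
By Lemma \ref{lem:layer}, the layers of $F_k^M$ are the $L_j^M(M^j)$ with $j\leq k$. For $j=1$ these functors are constant in $W$, so we assume that $j\geq2$.

For a partition $\lambda$ and $x\in(M\times W)^j$, put $C_\lambda(x)=\prod_{T\in\lambda}C_T(x)$. This is an open subset of $C_{\hat0}(x)$, and we write $\Phi_\lambda(x)$ for the homotopy fiber of the inclusion over $\delta=0$. Similarly, let $\Psi_\mu(x)$ be the homotopy fiber over $0$ of the inclusion
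\[\{\delta\in C_{\hat0}(x):x+\delta\notin\Delta_\mu\}\subseteq C_{\hat0}(x),\]
and let $\Th_\mu(x)$ be the cofiber of $\Sigma^\infty_+\Psi_\mu(x)\to\Sph$. These are the stalks of sheaves on $(M\times W)^j$, since they come from slices of open subsets of $(M\times W)^j\times X^j$. We write $\Th_\mu^M$ for the case $W=0$ and $\Th_\mu^W$ for the case $N=0$, so that $\Th_\mu\simeq\Th^M_\mu\boxtimes\Th^W_\mu$.

\begin{definition}
A \emph{pattern} of length $s$ consists of a partition $\nu$ and partitions $\mu_1,\dots,\mu_s>\hat0$ whose join is $\hat1$. We put
\[c=|\nu|,\qquad e=\sum_i\rho(\mu_i),\qquad g=e-c+1,\]
and we call $g$ the \emph{loop order}. Given $Z$, we put
\[E=\Gamma\Big((\R^N)^j;\,\big(\textstyle\bigotimes_i\Th^M_{\mu_i}\big)_{Z\cap\Delta_\nu}\Big).\]
\end{definition}

The homotopy colimit $K$ of the quotient maps from $\{1,\dots,j\}$ to the sets of blocks of $\nu,\mu_1,\dots,\mu_s$ is a connected graph of Euler characteristic $c-e$. Its first Betti number is therefore $g$. We have $s\leq e$ and $j-1\leq e$. It follows that
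\begin{equation}\label{eq:numerics}
0\leq j-c\leq g,\qquad 1-s-e-(j-c)\geq3-3g-2c.
\end{equation}

\begin{proposition}\label{prop:lie}
The functor $L=L_j^M(Z)$ maps to a tower of functors $L^{(s)}$, with $L^{(0)}=*$, having the following properties.
\begin{enumerate}
\item If $n=\dim X\geq3$, then the fiber of $L\to L^{(s)}$ is $((s+1)(n-2)-j(n+1))$-connective.
\item The fiber of $L^{(s)}\to L^{(s-1)}$ is $\Omega^\infty$ of the homotopy orbits under $\Sigma_j\times\Sigma_s$ of a spectrum-valued functor. This functor has a finite filtration with one quotient
\[S^{gW}\otimes E\otimes C\]
for each pattern of length $s$. Here $C$ depends only on the pattern, and it is a finite wedge of spheres of dimension at least $3-3g-2c$.
\end{enumerate}
The construction is natural in $M$ and $Z$.
\end{proposition}

We call these quotients the \emph{pieces} of $L$.

\begin{proof}
The space $C_\lambda$ is the limit of the $C_T$ with $T$ contained in a block of $\lambda$. For each proper subset $T$, there is a least partition with a block containing $T$, and it is not $\hat1$. By cofinality, $\lim_{\lambda<\hat1}C_\lambda\simeq\lim_{T\text{ proper}}C_T$. Over $\Conf_j(M\times W)$, where all these spaces are pointed, we therefore have
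\[\ell_j\cE_M\simeq\tfib_\lambda\Phi_\lambda:=\fib\big(\Phi_{\hat1}\to\lim_{\lambda<\hat1}\Phi_\lambda\big).\]
We define $L^{(s)}$ by replacing $\Phi_\lambda$ with $Q_s\Phi_\lambda$. By general position, $\Phi_\lambda$ is $(n-2)$-connected, and (1) follows.

Put $\overline\Phi_\lambda=\fib(\Sigma^\infty_+\Phi_\lambda\to\Sph)$, which is defined on all of $(M\times W)^j$. Since $\Sigma_j$ acts freely on $\Conf_j(X)$, the fiber in (2) is $\Omega^\infty$ of the homotopy orbits of
\[\Lie(s)\otimes\Gamma\Big(X^j;\ \big(\tfib_\lambda\overline\Phi_\lambda^{\otimes s}\big)_{Z\times W^j}\otimes\Sph_{\Conf_j(X)}\Big).\]
By Mayer--Vietoris, we have
\[\Sigma^\infty_+\Phi_\lambda\simeq\fib\Big(\Th_{\hat0}\to\lim_{\hat0<\mu\leq\lambda}\Th_\mu\Big),\qquad
\Sph_{\Conf_j(X)}\simeq\fib\Big(\Sph\to\lim_{\nu>\hat0}\Sph_{\Delta_\nu}\Big).\]
A functor on a finite poset is filtered by functors concentrated at a single element. For the element $\mu$, the resulting coefficient is the dual of a suspended partition complex. This is $\Lie(\mu)=\bigotimes_{T\in\mu}\Lie(|T|)$, a wedge of spheres of dimension $-\rho(\mu)$.

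Thus $\Sph_{\Conf_j(X)}$ is filtered with quotients $\Sph_{\Delta_\nu}\otimes\Lie(\nu)$. The diagram $\lambda\mapsto\overline\Phi_\lambda$ is filtered with one quotient for each $\mu>\hat0$, equal to $\Th_\mu\otimes\Lie(\mu)$ when $\lambda\geq\mu$ and to zero otherwise. Both filtrations are natural in $W$.

In the $s$th tensor power, the quotient indexed by $\mu_1,\dots,\mu_s$ is right Kan extended from the join of the $\mu_i$. Its total fiber is zero unless that join is $\hat1$, in which case it is its value at $\hat1$. We obtain one quotient for each pattern, namely
\[\Gamma\Big(X^j;\,\big(\textstyle\bigotimes_i\Th^M_{\mu_i}\big)_{Z\cap\Delta_\nu}\boxtimes\big(\bigotimes_i\Th^W_{\mu_i}\big)_{\Delta_\nu}\Big)\otimes C,\]
with $C=\Lie(s)\otimes\Lie(\nu)\otimes\bigotimes_i\Lie(\mu_i)$. The bound on $C$ is \eqref{eq:numerics}.

It remains to take sections in the direction of $W$. Consider the linear map
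\[\partial:\R^c=\Delta_\nu\longrightarrow R:=\bigoplus_i\R^j/\Delta_{\mu_i}.\]
Its kernel is the line of constants, so its cokernel has dimension $g$. Let $Y\subseteq R\otimes W$ be the image of the product of the $sj$ balls of radius $r$ in $W$. It is a bounded convex open neighborhood of $0$. The stalk of $\bigotimes_i\Th^W_{\mu_i}$ at $w\in W^c$ is $\Sigma^\infty Y/(Y\setminus\{-\partial w\})$. In other words, this sheaf is the pullback along $-\partial$ of the dualizing sheaf of $Y$, extended by zero.

Constant sections give a map, natural in $W$,
\[S^{\mathrm{coker}(\partial)\otimes W}\simeq\Sigma^\infty Y/\big(Y\setminus(\mathrm{im}(\partial)\otimes W)\big)\longrightarrow\Gamma\big(W^c;\textstyle\bigotimes_i\Th^W_{\mu_i}\big).\]
It is an equivalence, by homotopy invariance along the kernel of $\partial$ and Atiyah duality along its image. Since $Y$ is bounded, proper base change gives the same result after an external product with any sheaf on $(\R^N)^j$.
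\end{proof}

\begin{corollary}\label{cor:pieces}
For $g\geq1$, the functor $\DD_gL$ is built from the finitely many pieces of loop order $g$, by extensions and homotopy orbits as in Proposition \ref{prop:lie}. The space $P_0L$ has a finite tower whose layers are $\Omega^\infty$ of spectra built in the same way from the pieces of loop order zero. If $\dim X\geq3$ and all pieces of loop order greater than $g$ are $t$-connective at $W$, then so is the fiber of $L(W)\to P_gL(W)$.
\end{corollary}
\begin{proof}
For $s\geq g+j$, the fiber of $L\to L^{(s)}$ is killed by $P_g$, by (O2), and its connectivity at a fixed $W$ tends to infinity with $s$. On spectrum-valued functors, $P_g$ preserves all colimits. Now apply (O1) and (O4).
\end{proof}

For $N=0$ we have $E=\Sph$. Hence the spectra $\DD_gF_k(\R^n)$ are bounded below and of finite type, and the groups $\pi_iP_gF_k(\R^n)$ are finitely generated for $i\geq2$. For $n\geq4$ and fixed $k$, the connectivity of the fiber of $F_k(\R^n)\to P_gF_k(\R^n)$ tends to infinity with $g$.

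\subsection{Three calculations}

\begin{lemma}\label{lem:graphs}
Let $M\subseteq D$ be open. For the layer $L_j^M(M^j)$, we have, naturally in $M$,
\[E\simeq\Sigma^{N(g-1)}\Sigma^\infty_+\Map(K,M).\]
\end{lemma}
\begin{proof}
The bound $r$ is vacuous, so $\Th^M_\mu$ is locally constant. Its stalk is the $N\rho(\mu)$-fold suspension of $\Sigma^\infty_+$ of the homotopy fiber of $M^{|\mu|}\to M^j$. Since $M$ is bounded, $E$ is the spectrum of compactly supported sections over the framed manifold $M^c$. By Atiyah duality, it is $\Sigma^{Ne-Nc}\Sigma^\infty_+$ of the homotopy fiber product over $M^j$ of $M^{|\nu|}$ and the $M^{|\mu_i|}$. This fiber product is $\Map(K,M)$.
\end{proof}

\begin{lemma}\label{lem:convex}
Let $M\subseteq D$ be open. In the layer $L_j^D(Z)$, a stratum $M^a\times(D\setminus M)^{c-a}$ of $Z\cap\Delta_\nu$ contributes to $E$ the spectrum
\[\Sigma^{N(g-1)}\Sigma^\infty_+M^a\otimes(\Sigma^\infty SM)^{\otimes(c-a)},\]
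naturally in $M$.
\end{lemma}
\begin{proof}
The sheaf $\bigotimes_i\Th^D_{\mu_i}$ is constant with value $S^{Ne}$. The compactly supported cohomology of $M$ is $\Sigma^{-N}\Sigma^\infty_+M$, and that of $D\setminus M$ is the cofiber of its map to $\Sigma^{-N}\Sph$.
\end{proof}

\begin{lemma}\label{lem:cube}
For $g\geq1$, we have $\DD_gF_k^D(0)\simeq\Sigma^{-N}\DD_gF_k(\R^N)$, compatibly in $k$.
\end{lemma}
\begin{proof}
If $M$ is a product of intervals and $Z=M^j$, then $E$ is a tensor product over the coordinates. The factor for an interval $I$ is $E_I=\Gamma(\R^c;(S^e)_{O\cap I^c})$. Here $O$ is the convex open set on which coordinates in a common block of some $\mu_i$ differ by less than $2r$. It is the product of the diagonal line with a bounded set.

If $I$ is a half-line, then $E_I=0$. The square of spectra $E_I$ for the intervals $(-b,b)$, $(-\infty,b)$, $(-b,\infty)$ and $\R$ is Cartesian for large $b$, by Mayer--Vietoris. The spectrum $E_{(-b,b)}$ does not depend on $b$, so the square is Cartesian for $b=1$ as well. By Corollary \ref{cor:pieces}, replacing one factor $\R$ of $M$ by $(-1,1)$ desuspends $\DD_gF_k^M$. Do this $N$ times and apply Remark \ref{rem:scaling}.
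\end{proof}

\subsection{Two tools}
Let $N\geq3$. We consider pairs $M\subseteq M'$ of two types.
\begin{enumerate}
\item[(I)] $M'=D$, and $M$ is an $(m-2)$-connected open subset, where $m\geq3$.
\item[(II)] $M'=\R^N$ and $M=\R^N\setminus0$. In this case we put $m=N$.
\end{enumerate}
For $l\geq k$, let $\cR_{k,l}$ be the family of sets having at most $l$ elements, at most $k$ of which lie in $M\times W$. We define functors on $\cJ$ by
\[U_{k,l}=\Gamma(\cR_{k,l};\cE_{M'}),\qquad V_{k,l}=\fib(U_{k,l}\to U_{0,l}).\]
Restriction gives maps
\begin{equation}\label{eq:sandwich}
F_l^{M'}\longrightarrow U_{k,l}\longrightarrow F_k^{M'}.
\end{equation}
By Lemma \ref{lem:layer}, we have $\Gamma(\cR_{k,l};\cE_M)\simeq F_k^M$ and $\Gamma(\cR_{0,l};\cE_M)\simeq*$. The inclusion $\cE_M\subseteq\cE_{M'}$ therefore induces a map $F_k^M\to V_{k,l}$, whose fiber we call $Y_{k,l}$. All of this is covariant in $M$.

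The first tool says that $Y_{k,l}$ is small. It is proved in \S\ref{sec:complements}.

\begin{proposition}\label{prop:complement}
Let $M\subseteq M'$ be of type (I) or (II). For $g\geq1$ and $l\geq k+g$, the spectrum $\Sigma^{-N(g-1)}\DD_gY_{k,l}(0)$ is
\[\big(3-3g-2k+(m-2)(l+1-g-k)\big)\text{-connective}.\]
For fixed $k$, the connectivity of $\Omega P_0Y_{k,l}$ tends to infinity with $l$.
\end{proposition}

The second tool is the operation described in the introduction. It is constructed in \S\ref{sec:charp}. Given $g\geq1$, let $d$ be the least multiple of $p$ greater than $g$, and let $\tau$ be twice the sum of the base $p$ digits of $d$. We write $C_*$ for chains with coefficients in $\Fp$, and $\mathcal D(\Fp)$ for the derived $\infty$-category.

\begin{proposition}\label{prop:operation}
There are connective objects $\Pi_0,\dots,\Pi_d$ of $\mathcal D(\Fp)$, with finite dimensional homology and $H_\tau(\Pi_0)\neq0$, for which the following holds. For every $b$, there exist an integer $m\geq3$, a finite poset $\cQ$, an order preserving family $(M_\alpha)_{\alpha\in\cQ}$ of $(m-2)$-connected subcomplexes of a finite simplicial complex, and an $\Fp$-linear colimit preserving functor
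\[\Lambda:\mathrm{Fun}(\cQ,\mathcal D(\Fp))\longrightarrow\mathcal D(\Fp)\]
with these properties.
\begin{enumerate}
\item If all values of $H$ are $(d+1)(m-2)$-connective, then $\Lambda H$ is $b$-connective.
\item If $K$ is a connected graph with first Betti number $g$, then $\Lambda\big(C_*\Map(K,M_\alpha)\big)$ is $b$-connective.
\item For $0\leq c\leq d$, the complex $\Lambda\big(\widetilde C_*(SM_\alpha)^{\otimes c}\big)$ has the homology of $\Pi_c$ in degrees below $b$.
\end{enumerate}
\end{proposition}

\subsection{Trees}

\begin{theorem}\label{thm:trees}
For $i\geq2$, the map $\epsilon$ induces an isomorphism $\pihat_i(P_0F_\bullet)\cong\pi^s_{i+1}\otimes\Z_p$.
\end{theorem}
\begin{proof}
Take $N\geq i+4$ and the pair of type (II). We claim first that $P_0F_k^M\to P_0F_1^M$ is an equivalence. By Remark \ref{rem:scaling}, we may pass to the colimit over $r$. It then suffices to show that $\colim_rE=0$ for each pattern of loop order zero, with $Z=M^j$. For such a pattern, $c=j$, $e=j-1$, and $K$ is a tree.

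Let $\cG^r=(\bigotimes_i\Th^M_{\mu_i})_{M^j}$, and let $q:(\R^N)^j\to\R^N$ be the first projection. It is proper on the support of $\cG^r$, so $E=\Gamma(\R^N;q_!\cG^r)$. The trivial normal bundles of the diagonals give a map from $\cG^r$ to the constant sheaf $S^{Ne}$ on $M\times(\R^N)^{j-1}$. Applying $q_!$, we obtain
\[q_!\cG^r\longrightarrow\Sph_M.\]
For fixed $r$, this map is an equivalence far from the origin. Indeed, on the fiber of $q$ over such a point, $\cG^r$ is constant on a convex open set and zero elsewhere. In the colimit over $r$, the map on any stalk in $M$ is the augmentation $\Sigma^\infty_+\Map_*(K,M)\to\Sph$, as in Lemma \ref{lem:graphs}. This is an equivalence because $K$ is a tree. The fibers of these maps thus have compact support and vanishing colimit, so
\[\colim_rE\simeq\Gamma(\R^N;\Sph_{\R^N\setminus0})=0.\]
This proves the claim. By Example \ref{ex:sphere}, $\epsilon$ identifies $\pi_iP_0F_k^M$ with $\pi_{i+1}G(N)\cong\pi^s_{i+1}$.

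Next, the layers of $U_{0,l}$ are the $L_j^{\R^N}(\{0\})$. The first is contractible. For the others, a piece of loop order zero has $E=S^{Ne}$ and $c=e+1\geq2$, so it is $(N-1)$-connective. Hence $P_0U_{0,l}$ is $(N-1)$-connective. Together with Proposition \ref{prop:complement}, this shows that
\[\pi_iP_0F_k^M\longrightarrow\pi_iP_0U_{k,l}\]
is an isomorphism when $l$ is large compared with $k$. By \eqref{eq:sandwich}, the inverse systems $(U_{k,l})$ and $(F_k^{\R^N})$ are pro-isomorphic. Therefore $\pihat_i(P_0F_\bullet^M)\cong\pihat_i(P_0F_\bullet^{\R^N})=\pihat_i(P_0F_\bullet)$.
\end{proof}

\subsection{Loops}

\begin{lemma}\label{lem:pro}
Let $Y_\bullet$ be a tower of spectra, each bounded below and of finite type. Suppose that $\lim_kH_t(Y_k;\Fp)$ is finite for all $t$ and zero for $t<t_0$. Then $\pihat_i(Y_\bullet)$ is finitely generated over $\Z_p$ for all $i$ and zero for $i<t_0$.
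\end{lemma}
\begin{proof}
Let $J_q$ be the $q$th Postnikov section of $\Sph/p$. It is a finite extension of nonnegative suspensions of $H\Fp$. Limits of finite groups are exact, so $\lim_k\pi_i(Y_k\otimes J_q)$ is finite, is zero for $i<t_0$, and is independent of $q$ for $q>i-t_0$. Since each $Y_k$ is bounded below, exchanging limits identifies the stable value with $\lim_k\pi_i(Y_k/p)$. This group contains $\pihat_i(Y_\bullet)/p$. Now apply Nakayama's lemma for compact $\Z_p$-modules.
\end{proof}

\begin{theorem}\label{thm:loops}
For $g\geq1$ and $n\geq3$, the $\Z_p$-module $\pihat_i(\DD_gF_\bullet(\R^n))$ is finitely generated for all $i$. It vanishes for $i<gn+3-3g-2d-\tau$.
\end{theorem}
\begin{proof}
Put $X_k=\Sigma^{-gn}H\Fp\otimes\DD_gF_k(\R^n)$. By (O3) and the Thom isomorphism, the tower $X_\bullet$ depends only on the parity of $n$. Fix $t$ and $k$, and put $l=k+g+d$. By Lemma \ref{lem:pro}, it suffices to bound the rank of
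\begin{equation}\label{eq:transition}
H_t(X_l)\longrightarrow H_t(X_k)
\end{equation}
independently of $k$, and to show that this rank is zero for $t<3-3g-2d-\tau$.

Call a complex \emph{negligible} if it is $(t+\tau+1)$-connective. Choose $b>\tau$ with $b+3-3g-2l>t+\tau$, and apply Proposition \ref{prop:operation}. Embed the resulting simplicial complex in the cube $D\subseteq\R^N$, where $N\equiv n\pmod2$ is large. Replace each $M_\alpha$ by its open $\varepsilon$-neighborhood, for a single small $\varepsilon$. We obtain a $\cQ$-indexed diagram of pairs of type (I).

For a functor $F$ on $\cJ$ depending on $M_\alpha$, write
\[\widetilde F=\Sigma^{-N(g-1)}H\Fp\otimes\DD_gF(0),\]
regarded as a functor of $\alpha$. By Lemma \ref{lem:cube}, $\widetilde F_k^D$ is the constant functor $X_k$. Applying $\Lambda$ to \eqref{eq:sandwich} therefore gives a factorization
\[\Lambda(\Fp)\otimes X_l\longrightarrow\Lambda\widetilde U_{k,l}\longrightarrow\Lambda(\Fp)\otimes X_k.\]
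Since $H_\tau\Lambda(\Fp)\neq0$, the rank of \eqref{eq:transition} is at most $\dim H_{t+\tau}(\Lambda\widetilde U_{k,l})$.

By Corollary \ref{cor:pieces}, Lemma \ref{lem:graphs} and property (2), the complex $\Lambda\widetilde F_k^M$ is negligible. By Proposition \ref{prop:complement} and property (1), so is $\Lambda\widetilde Y_{k,l}$. Hence $\Lambda\widetilde V_{k,l}$ is negligible, and $H_{t+\tau}(\Lambda\widetilde U_{k,l})$ injects into $H_{t+\tau}(\Lambda\widetilde U_{0,l})$.

The layers of $U_{0,l}$ are the $L_j^D((D\setminus M)^j)$. By Lemma \ref{lem:convex}, the functor $\widetilde U_{0,l}$ is built from the pieces
\[\widetilde C_*(SM_\alpha)^{\otimes c}\otimes C,\]
where $C$ is $(3-3g-2c)$-connective. If $c>d$, then such a piece is $(3-3g+(d+1)(m-2))$-connective, so $\Lambda$ makes it negligible. If $c\leq d$, then $j\leq d+g$ by \eqref{eq:numerics}. There are finitely many such patterns, independently of $k$. By property (3), $\Lambda$ sends each of these pieces to a complex having the homology of $\Pi_c\otimes C$ through degree $t+\tau$.

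The spectral sequences for the filtrations and for the homotopy orbits now bound $\dim H_{t+\tau}(\Lambda\widetilde U_{0,l})$ in terms of $p$, $g$ and $t$ alone. They also show that this group vanishes when $t+\tau<3-3g-2d$.
\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Let $n\geq6$ and $i\geq2$, and evaluate all functors at $\R^n$. The tower $P_gF_k$ converges to $F_k$ for each $k$, so
\[\pihat_i(F_\bullet)=\lim_g\pihat_i(P_gF_\bullet).\]
For $g\geq1$, there is an exact sequence
\[\pihat_i(\DD_gF_\bullet)\to\pihat_i(P_gF_\bullet)\to\pihat_i(P_{g-1}F_\bullet)\to\pihat_{i-1}(\DD_gF_\bullet).\]
Since $d\leq g+p$, Theorem \ref{thm:loops} shows that $\pihat_*(\DD_gF_\bullet)$ is finitely generated in each degree and vanishes below degree
\[g(n-5)+3-2p-\tau.\]
For fixed $p$ we have $\tau=O(\log g)$, so this bound tends to infinity with $g$. Together with Theorem \ref{thm:trees}, this shows that $\pihat_i(F_\bullet)$ is finitely generated. By Lemma \ref{lem:completion} and Proposition \ref{prop: retract}, the group $\pi_{i+1}\Aut(\Ehat_n)$ is a retract of it. This proves Theorem \ref{thm:B}.

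We also have $\tau\leq2d/p\leq g+2$. The bound above is thus at least $g(n-6)+1-2p$, which is at least $n-2p-5$. For $2\leq i<n-2p-5$, it follows that $\pihat_i(F_\bullet)\cong\pihat_i(P_0F_\bullet)$. By Theorem \ref{thm:trees}, the map
\[\epsilon_*:\pihat_i(F_\bullet)\longrightarrow\pi_{i+1}G(n)\otimes\Z_p\cong\pi^s_{i+1}\otimes\Z_p\]
is then an isomorphism. It factors through the surjection onto $\pi_{i+1}\Aut(\Ehat_n)$, so both factors are isomorphisms. This proves Theorem \ref{thm:A}.
\end{proof}

\begin{remark}
In degrees $i\geq4$, the spaces $\Aut(\E_n)$ and $\Aut(\Ehat_n)$ have the same mod $p$ homotopy groups, since both are computed as $\lim_k\pi_i(A_k;\Z/p)$. For $n\geq6$, the mod $p$ homotopy groups of the uncompleted space $\Aut(\E_n)$ are therefore finite in these degrees.
\end{remark}

\section{Complements}\label{sec:complements}
In this section we prove Proposition \ref{prop:complement}. Fix a pair $M\subseteq M'$ of type (I) or (II). Let $\cE'\subseteq\cE_{M'}$ consist of the piecewise translations that fix the points outside $M\times W$. Thus $\cE_M\subseteq\cE'$, but in $\cE'$ a point of $M\times W$ is allowed to leave that set. The map $F_k^M\to V_{k,l}$ factors through $\Gamma(\cR_{k,l};\cE')$, and we study the two factors in turn.

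\subsection{Isotopy extension}

\begin{lemma}\label{lem:extension}
The map $\Gamma(\cR_{k,l};\cE')\to V_{k,l}$ is an equivalence.
\end{lemma}
\begin{proof}
Remark \ref{rem:scaling} applies to both sides, so we may pass to the colimit over $r$. On $j$th layers, the map is induced by $\ell_j\cE'\to\ell_j\cE_{M'}$, over the configurations in $M'\times W$ having between $1$ and $k$ points in $M\times W$. Let $\cG^r$ be the fiber of this map of sheaves, extended by the base point. It is pulled back from the quotient by translations in $W$, and we may take sections over that quotient.

There $\cG^r$ has compact support. Indeed, if a configuration splits into two groups that are far apart compared with $r$, then each of the two cubes is an external product, and its total fiber is trivial. This suffices in type (I). In type (II), the two sheaves also agree at configurations missing $0\times W$.

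It remains to show that the stalks of $\cG^r$ have trivial colimit. For a configuration $T\subseteq M'\times W$, write $T'$ for its part in $M\times W$ and $T''$ for the rest. In the colimit, the stalks of $\cE'$ and $\cE_{M'}$ are the first two terms of the Fadell--Neuwirth fiber sequence
\[\Conf_{T'}((M'\times W)\setminus T'')\longrightarrow\Conf_T(M'\times W)\longrightarrow\Conf_{T''}(M'\times W).\]
Let $T$ range over the subsets of a configuration with at least one point in $M\times W$. The cube formed by the third term is then constant in one direction, so its total fiber is trivial.
\end{proof}

\subsection{Avoiding finite sets}

\begin{lemma}\label{lem:stable avoid}
For $l\geq k+sk$, the following map is an equivalence:
\[\Gamma(\cR_{k,l};\Sigma^\infty_+\cE_M^{\,s})\longrightarrow\Gamma(\cR_{k,l};\Sigma^\infty_+\cE'^{\,s}).\]
\end{lemma}
\begin{proof}
Consider compact sets $A\subseteq X$ that contain $(x+B_r)\setminus(M\times W)$ for every $x\in A\cap(M\times W)$. The interiors of such sets exhaust $X$. It therefore suffices to prove the claim over $\cR=\cR_{k,l}\cap\Ran(A)$.

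Put $A'=A\setminus(M\times W)$. Consider the set of subsets $T\subseteq A\setminus A'$ with $|T|\leq k$, with basic open sets $\{T:T\subseteq O\}$ for $O\supseteq A'$ open. The map $S\mapsto S\setminus A'$ from $\cR$ to this space is continuous. We push both sheaves forward along it and compare stalks. By Lemma \ref{lem:layer} and compactness, the stalk at $T$ is given by sections over $\Ran_{\leq l}(T\cup A')$.

For $T'\subseteq T$, let $C_{T'}$ be the stalk of $\cE_{M'}$ at $T'$, regarded as an open subset of $X^{T'}$. For compact $A''\subseteq A'$, put
\[H(T',A'')=\Sigma^\infty_+\{y\in C_{T'}^{\,s}:\text{no coordinate of }y\text{ lies in }A''\}.\]
On $\Ran_{\leq l}(T\cup A')$, the sheaf $\Sigma^\infty_+\cE'^{\,s}$ is the one associated with this functor of the compact set $T'\cup A''$. We claim that its global sections are $H(T,A')$.

By Atiyah duality and inclusion--exclusion, $H(T',A'')$ is the total fiber of a cube indexed by the subsets $J$ of the set of coordinates. Its entries have the form $\Gamma((A'')^J;\cG_J)$, where $|J|\leq sk$. The sheaf $\cG_J$ on $X^J$ is the pushforward with compact supports of the dualizing sheaf of $C_{T'}^{\,s}$.

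Any contravariant stable diagram on the subsets of $T$ is a finite extension of right Kan extensions of its total fibers. So $H$ is built by finitely many extensions from functors that equal $\Gamma((A'')^J;\cG)$ when $T'$ contains a given subset $T_0$, and that vanish otherwise. Each of these is the pushforward of $\cG$ along the map
\[(A')^J\longrightarrow\Ran_{\leq l}(T\cup A'),\qquad z\mapsto T_0\cup\{z_a:a\in J\},\]
which is defined because $l\geq k+sk$. The claim holds for such pushforwards, and hence for $H$.

By the choice of $A$, we have $H(T,A')=\Sigma^\infty_+(\cE_M)_T^{\,s}$. The same argument, with no dependence on $A''$, shows that this is also the spectrum of sections of $\Sigma^\infty_+\cE_M^{\,s}$.
\end{proof}

\begin{corollary}\label{cor:limit}
The map $F_k^M(W)\to\lim_lV_{k,l}(W)$ is an equivalence for every $W$.
\end{corollary}
\begin{proof}
The stalks of $\cE_M$ and $\cE'$ are simply connected, by general position and the assumptions on $M$. Sections over $\cR_{k,l}$ lower connectivity by a bounded amount. For either sheaf $\cE$, we therefore have
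\[\Gamma(\cR_{k,l};\cE)\simeq\lim_s\Gamma(\cR_{k,l};Q_s\cE).\]
For the same reason, sections commute with the homotopy orbits in the layers of $Q_s$. The spectrum $(\Sigma^\infty\cE)^{\otimes s}$ is a total fiber of the $\Sigma^\infty_+\cE^t$ with $t\leq s$. Lemma \ref{lem:stable avoid} thus shows that $Q_s\cE_M$ and $Q_s\cE'$ have the same sections once $l\geq k+sk$. Take the limit over $s$ and $l$, and apply Lemma \ref{lem:extension}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:complement}}
For $l'>l$, let $Y^{l'}$ be the fiber of $V_{k,l'}\to V_{k,l}$. By Corollary \ref{cor:limit}, we have $Y_{k,l}\simeq\lim_{l'}Y^{l'}$. The layers of $Y^{l'}$ are the functors $L_j^{M'}(Z)$ with $l<j\leq l'$, where $Z$ is the locus on which between $1$ and $k$ coordinates lie in $M$.

Consider a pattern of loop order $h$. The set $Z\cap\Delta_\nu$ is a finite union of strata $M^a\times(M'\setminus M)^{c-a}$, where
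\[a\leq k,\qquad c-a\geq j-h-k.\]
The contribution of such a stratum to $E$ is $(N(h-1)+m(c-a))$-connective. In type (I), this is Lemma \ref{lem:convex}. In type (II), it holds because the sheaf is $Ne$-connective and the stratum has dimension $Na$. Hence the corresponding piece has connectivity at least
\begin{equation}\label{eq:tail}
h\dim W+N(h-1)+3-3h-2k+(m-2)\max(0,\,j-h-k).
\end{equation}

Fix $g\geq0$. Since $N\geq3$, the pieces with $h>g$ are $((g+1)\dim W-N-2k)$-connective, uniformly in $j$. By Corollary \ref{cor:pieces}, the fiber of $Y_{k,l}\to\lim_{l'}P_gY^{l'}$ satisfies the hypothesis of (O2), after looping. The target is polynomial of degree at most $g$, so
\[P_gY_{k,l}\simeq\lim_{l'}P_gY^{l'}.\]
For $g=0$, the second assertion of the proposition now follows from \eqref{eq:tail}.

For $g\geq1$, the tower $\DD_gY^{l'}$ is eventually constant in each degree, again by \eqref{eq:tail}. Its limit is polynomial of degree at most $g$, and its connectivity grows like $g\dim W$. The limit is therefore homogeneous, so it is $\DD_gY_{k,l}$. The first assertion is \eqref{eq:tail} with $h=g$, $W=0$ and $j\geq l+1$.\qed

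\section{Graphs in characteristic $p$}\label{sec:charp}
In this section we prove Proposition \ref{prop:operation}.

\subsection{The additive group}
For a finite set $I$, let $J(I)$ be the kernel of the augmentation $\Fp[I]\to\Fp$. Writing $[q]=\{0,\dots,q\}$ and $\Sym^d$ for the ordinary symmetric power, we define a contravariant functor of $I$ by
\[\Pi(I)=\big(\Tot\,\Sym^dJ(I\sqcup[\bullet])\big)^\vee.\]
The normalized cochains vanish above degree $d$, so $\Pi(I)$ is connective with finite dimensional homology. If $I$ is nonempty, an extra codegeneracy gives $\Pi(I)\simeq(\Sym^dJ(I))^\vee$.

Let $\Pi_c$ be the total cofiber of the cube $I\mapsto\Pi(I)$, indexed by the subsets of a set with $c$ elements. It is connective, and $\Pi_0=\Pi(\varnothing)$. Let $K_\bullet$ be the standard simplicial wedge of $g$ circles, so that $K_q$ has $1+gq$ elements.

\begin{lemma}\label{lem:Pi}
We have $H_\tau(\Pi_0)\neq0$, we have $\Pi_c=0$ for $c>d$, and we have $\Tot_d\,\Pi(K_\bullet)=0$.
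\end{lemma}
\begin{proof}
The space $\Sym^dJ([q])$ consists of the translation invariant forms of degree $d$ in $q+1$ variables. Hence $\Pi_0$ is dual to the weight $d$ part of the cohomology of the additive group scheme over $\Fp$. This cohomology contains a polynomial algebra on classes of degree $2$ and weights $p,p^2,\dots$ \cite[I.4.27]{Ja}. Since $p$ divides $d$, the base $p$ expansion of $d$ gives a nonzero monomial of weight $d$ and degree $\tau$.

For fixed $q$, the total cofiber of the cube $I\mapsto\Sym^dJ(I\sqcup[q])$ is spanned by the monomials involving each of the $c$ elements. There are none if $c>d$.

Finally, $\Sym^dJ(K_\bullet)$ is the weight $d$ part of the bar complex of a polynomial algebra on $g$ generators. Its normalized chains vanish above degree $d$. Its homology is $\bigwedge^d\Fp^g$, which is zero because $d>g$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:operation}}
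Let $\mathrm{Fin}$ be a skeleton of the category of sets with at most $1+gd$ elements. For a functor $H$ from finite spaces to $\mathcal D(\Fp)$, put
\[\Lambda_\infty H=\int^{I\in\mathrm{Fin}}\Pi(I)\otimes H(I).\]
Write $H_c(M)=\widetilde C_*(SM)^{\otimes c}$. By the Yoneda lemma, $\Lambda_\infty$ sends the functor $C_*(M^I)$ to $\Pi(I)$, naturally in $I\in\mathrm{Fin}$. It therefore sends $H_c$ to $\Pi_c$ for $c\leq1+gd$. By Lemma \ref{lem:Pi}, it kills the functor
\[H_K(M)=\Tot_d\,C_*(M^{K_\bullet}).\]

We must next arrange that only highly connected spaces are used. Choose $m\geq3$ with $m\geq b+2d+2$. Following Goodwillie \cite{Go}, put
\[TH(M)=\lim_{U_1,\dots,U_m}H(M*U_1*\dots*U_m),\]
where the $U_i$ range over the nonempty subsets of $[d]$. The joins are $(m-2)$-connected, even if $M$ is empty, and the limit lowers connectivity by at most $md$.

For $c\leq d$, the functor $H_c$ is $d$-excisive, so $H_c\simeq TH_c$. For any $c$, the functor $TH_c$ is the tensor product of $H_c$ with a fixed complex. So $\Lambda_\infty$ kills both $H_c$ and $TH_c$ when $d<c\leq1+gd$. It follows that $\Lambda_\infty H\to\Lambda_\infty TH$ is an equivalence whenever $H$ is built from the $H_c$ with $c\leq1+gd$ by finitely many shifts and extensions. This includes $H_K$. Thus
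\begin{equation}\label{eq:values}
\Lambda_\infty TH_c\simeq\Pi_c\quad(c\leq d),\qquad\Lambda_\infty TH_K\simeq0.
\end{equation}

We now make the construction finite. The coend $\Lambda_\infty TH$ is a colimit of the objects $\Pi(I')\otimes TH(I)$ over the finite category of twisted arrows $I\to I'$ in $\mathrm{Fin}$. For the finitely many functors in \eqref{eq:values}, these objects are bounded below. We may therefore restrict the colimit to a finite skeleton of the nerve without changing their homology in degrees below $b$. This finite simplicial set receives a cofinal map from a finite poset $\cQ_0$ \cite[4.2.3.16]{HTT}. We obtain arrows $I_\beta\to I'_\beta$, for $\beta\in\cQ_0$.

The homotopy colimit of the sets $I_\beta$ over $\cQ_0$ is a finite simplicial complex. The part $\widetilde I_\beta$ lying over $\{\beta'\leq\beta\}$ is a subcomplex, naturally equivalent to $I_\beta$. Let $\cQ$ be the poset of tuples $\alpha=(\beta,U_1,\dots,U_m)$, and put
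\[M_\alpha=\widetilde I_\beta*U_1*\dots*U_m,\qquad
\Lambda H=\colim_{\beta\in\cQ_0}\ \Pi(I'_\beta)\otimes\lim_{U_1,\dots,U_m}H(\beta,U_1,\dots,U_m).\]
This functor is $\Fp$-linear and preserves colimits. It lowers connectivity by at most $md$, and
\[(d+1)(m-2)-md=m-2d-2\geq b.\]
This proves (1), and (3) follows from \eqref{eq:values}.

For (2), we may assume that $K$ is the realization of $K_\bullet$. For simply connected $M$, the Eilenberg--Moore--Anderson theorem \cite{An,Bo} gives
\[C_*\Map(K,M)\simeq\Tot\,C_*(M^{K_\bullet}).\]
If $M$ is $(m-2)$-connected, then the $q$th normalized term has at least $q$ tensor factors of reduced chains, so it is $q(m-1)$-connective. The fiber of $C_*\Map(K,M)\to H_K(M)$ is therefore $(d+1)(m-2)$-connective. By (1), $\Lambda$ sends this fiber to a $b$-connective complex. By \eqref{eq:values}, it does the same to $H_K$. This proves (2).\qed

\end{document}
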